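\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\on}{\operatorname}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Energy identity for min-max solutions of Allen--Cahn systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that min-max solutions of the vector-valued Allen--Cahn equation satisfy equipartition of energy in the limit and concentrate on stationary rectifiable varifolds whose density is a finite sum of energies of one-dimensional connections. This holds in every dimension and for general multi-well potentials, along a set of parameters of logarithmic density one. The proof combines an entropy condition with a Pohozaev type estimate in which the discrepancy enters only through its total integral.
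\end{abstract}

\maketitle

\section{Introduction}
Let $(M^n,g)$, $n\ge 2$, be a closed connected Riemannian manifold, which we regard as a submanifold of some $\R^L$, and let $W:\R^N\to[0,\infty)$ be a smooth multi-well potential. By this we mean that $Z=W^{-1}(0)$ is finite with at least two elements, that $D^2W$ is positive definite on $Z$, and that for some $c_W,R_W>0$
\begin{align}
y\cdot DW(y)\ge c_W|y|^2\qquad\text{if }|y|\ge R_W. \label{growth}
\end{align}
For $0<\eps<1$ the Allen--Cahn energy of $u:M\to\R^N$ is
\begin{align}
E_\eps(u)=\int_M e_\eps(u)\,dv_g,\qquad e_\eps(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps}, \label{energy}
\end{align}
and by a critical point we mean a smooth solution of
\begin{align}
\eps^2\Delta u=DW(u). \label{AC}
\end{align}
A \emph{connection} is a non-constant solution $\omega:\R\to\R^N$ of $\omega''=DW(\omega)$ with
\[
E(\omega)=\int_\R\Big(\frac12|\omega'|^2+W(\omega)\Big)<\infty .
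\]
It has limits $\omega(\pm\infty)\in Z$, and its energy is at least a constant $\sigma=\sigma(W)>0$ (see Lemma \ref{ode}). The geometric interest of \eqref{AC} lies in the expectation that for small $\eps$ a solution consists of connections placed across a minimal interface.

For $N=1$ and a double-well potential this is a theorem of Hutchinson \& Tonegawa \cite{HT}. For critical points with bounded energy, the two terms of $e_\eps$ have the same limit, the energy converges to a stationary varifold, and the density is an integer multiple of the energy of the connection. On this basis, and using \cite{TW}, Guaraco \cite{Gu} turned min-max solutions of \eqref{AC} into minimal hypersurfaces. The starting point of \cite{HT} is Modica's inequality \cite{Mo}: up to a small error, the discrepancy
\begin{align}
\xi_\eps(u)=\frac\eps2|\nabla u|^2-\frac{W(u)}{\eps} \label{disc}
\end{align}
is pointwise non-positive. This gives an $(n-1)$-dimensional monotonicity formula.

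Systems are needed to describe interfaces with triple junctions, such as soap films and grain boundaries, and it is a long-standing problem to carry the scalar theory over to them (see the introduction of \cite{Be}). Modica's inequality is false for systems. For $n=2$ Bethuel \cite{Be} nevertheless proved that the energy concentrates on a rectifiable set and that the limit of the potential energy is a stationary varifold. He also pointed out that the expected picture fails in general. There are so-called pseudo-profiles, which oscillate along the interface on the scale $\eps$, are not made of connections and violate equipartition (see also \cite{BLO} and Remark \ref{example}). This leaves the question whether the picture is correct for the solutions produced by min-max methods, and so whether Guaraco's construction of minimal interfaces has a counterpart for systems.

We answer this question affirmatively in all dimensions, using an idea of Lamm \cite{La}. He proved the energy identity for two approximations of harmonic maps from surfaces by observing that the error in the Pohozaev identity is, on each dyadic scale, bounded by the logarithmic derivative of the energy with respect to the approximation parameter. For min-max critical points this derivative can be made so small that the errors may be summed over all scales. For the Allen--Cahn energy we have
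\[
\eps\,\partial_\eps E_\eps(u)=\int_M\xi_\eps(u)\,dv_g ,
\]
and our first result says that an entropy condition like the one in \cite{La} can take the place of Modica's inequality.

\begin{theorem}\label{main}
Let $\eps_k\to0$ and let $u_k$ be critical points of $E_{\eps_k}$ with $E_{\eps_k}(u_k)\le\Lambda$. Suppose that
\begin{align}
\liminf_{k\to\infty}\ \log\Big(\frac1{\eps_k}\Big)\int_M\xi_{\eps_k}(u_k)\,dv_g<\infty. \label{ent}
\end{align}
Then a subsequence converges in $L^1$ to a map $u_0\in BV(M,Z)$, and there are a closed countably $(n-1)$-rectifiable set $\Sigma\subset M$ with unit normal $\nu$ and a function $\theta:\Sigma\to[\sigma,\infty)$ such that the following holds along this subsequence.
\begin{itemize}
\item[(i)] We have $e_{\eps_k}(u_k)\,dv_g\rightharpoonup\mu=\theta\,\HH^{n-1}\res\Sigma$, and the varifold given by $\Sigma$ and $\theta$ is stationary in $M$.
\item[(ii)] The energy is equipartitioned and has no tangential part:
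\begin{align}
\frac{W(u_k)}{\eps_k}\,dv_g\rightharpoonup\frac12\mu,\qquad \eps_k\,du_k\otimes du_k\,dv_g\rightharpoonup\nu\otimes\nu\,\mu. \label{equi}
\end{align}
\item[(iii)] For $\HH^{n-1}$-almost every $x\in\Sigma$ there are finitely many connections $\omega^1,\dots,\omega^l$ with
\begin{align}
\theta(x)=\sum_{i=1}^lE(\omega^i). \label{identity}
\end{align}
They form a chain between the traces $u_0^\pm(x)$ of $u_0$ on the two sides of $\Sigma$:
\begin{align}
\omega^1(-\infty)=u_0^-(x),\quad \omega^i(+\infty)=\omega^{i+1}(-\infty),\quad \omega^l(+\infty)=u_0^+(x). \label{chain}
\end{align}
\end{itemize}
\end{theorem}

\begin{remark}
By Allard's regularity theorem \cite{Al}, a relatively open and dense subset of $\Sigma$ is a smooth minimal hypersurface. If the energies of all connections are integer multiples of one number, the limit is an integral varifold after division by this number. If $n=2$ and these energies take only finitely many values below each level, then \eqref{identity} and \cite{AA} show that $\Sigma$ is a finite geodesic net. This rules out the singularities of infinite type discussed in \cite{Be}.
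\end{remark}

\begin{remark}\label{example}
Since \eqref{equi} implies $\int_M\xi_{\eps_k}(u_k)\to0$, condition \eqref{ent} is necessary up to the logarithmic factor. It cannot be dropped, as a twisted periodic version of the classical Bloch wall \cite{STB} shows. Let $\alpha,\lambda>0$ with $\alpha+\lambda^2<\frac12$ and
\[
W(v,w)=\tfrac14(1-v^2-|w|^2)^2+\tfrac\alpha2|w|^2,\qquad (v,w)\in\R\times\mathbb C .
\]
Let $\on{sn},\on{cn},\on{dn}$ be the Jacobi functions of modulus $\kappa$, and put $r^2\kappa^2=\alpha+\lambda^2$, $p^2=1-r^2(1-\kappa^2)$ and $q^2=1-r^2(1+\kappa^2)$. Then
\[
u_k(x)=\big(p\on{sn}(rx_1/\eps_k),\ q\on{cn}(rx_1/\eps_k)\,e^{ikx_2}\big),\qquad \eps_k=\lambda/k,
\]
solves \eqref{AC} on $(\R/2\pi\mathbb Z)^2$ if $\kappa=\kappa_k\to1$ is chosen so that the least period in $x_1$ is $2\pi$. As $\eps_ke_{\eps_k}(u_k)\le C\on{dn}^2(rx_1/\eps_k)$, the energy is bounded and concentrates on the circles $x_1=0$ and $x_1=\pi$. But $\int\eps_k|\partial_2u_k|^2$ and $\int\xi_{\eps_k}(u_k)$ converge to the same positive number, so both parts of \eqref{equi} fail.
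\end{remark}

Next we show that min-max methods produce solutions with bounded entropy. For this we assume that $D^2W$ is bounded, so that $E_\eps$ has a Lipschitz gradient on $W^{1,2}(M,\R^N)$ and its negative gradient flow exists for all times. This can be arranged by changing $W$ outside $B_{R_W}$ while keeping \eqref{growth} with a possibly smaller $c_W$. By the maximum principle, such a change affects neither the critical points nor the connections.

\begin{lemma}\label{entropy}
Assume that $D^2W$ is bounded. Let $\mathcal F$ be a collection of non-empty compact subsets of $W^{1,2}(M,\R^N)$ which is invariant under the negative gradient flow of every $E_\eps$, and suppose that
\begin{align}
\beta(\eps)=\inf_{F\in\mathcal F}\max_{u\in F}E_\eps(u)\le\Lambda\qquad\text{for }0<\eps<1. \label{minmax}
\end{align}
Then $\beta$ is locally Lipschitz. If $\beta$ is differentiable at $\eps$, there is a critical point $u_\eps$ with
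\begin{align}
E_\eps(u_\eps)=\beta(\eps),\qquad\int_M\xi_\eps(u_\eps)\,dv_g\le\eps\beta'(\eps). \label{deriv}
\end{align}
Moreover, for all $K>0$ and $0<\delta<1$ the set $\mathcal B_K=\{\eps:\eps\log(1/\eps)\beta'(\eps)>K\}$ satisfies
\begin{align}
\int_{\mathcal B_K\cap(\delta,1)}\frac{d\eps}{\eps}\le\frac{C(M,W,\Lambda)}{K}\log\frac1\delta. \label{bad}
\end{align}
\end{lemma}

The Lemma applies to paths between two wells and, if $W$ is invariant under a group of orthogonal maps, to equivariant families satisfying \eqref{minmax}, such as those used in \cite{GG} for $N=1$. We say that a measurable set $\mathcal G\subset(0,1)$ has \emph{logarithmic density one} if $\int_{\mathcal G\cap(\delta,1)}d\eps/\eps=(1+o(1))\log(1/\delta)$ as $\delta\to0$. The answer to the question above is the following.

\begin{corollary}\label{coro}
In the situation of Lemma \ref{entropy} there is a set $\mathcal G$ of logarithmic density one such that, for every sequence $\eps_k\to0$ in $\mathcal G$, the min-max solutions $u_{\eps_k}$ satisfy all conclusions of Theorem \ref{main}.

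If $a\ne b$ are points of $Z$ and $\mathcal F$ consists of the continuous paths between the constant maps $a$ and $b$, then the assumptions of Lemma \ref{entropy} hold and $\Sigma$ is non-empty.
\end{corollary}

\begin{proof}
Let $\mathcal D$ be the set where $\beta$ is differentiable. For $\eps\in\mathcal D$ put
\[
\pi(\eps)=\big(e_\eps(u_\eps)\,dv_g,\ \eps\,du_\eps\otimes du_\eps\,dv_g\big).
\]
These pairs lie in a bounded set of measures, on which we metrize weak convergence. Let $\mathcal C$ be the set of pairs $(\mu,\nu\otimes\nu\,\mu)$ which come from stationary rectifiable $(n-1)$-varifolds in $M$ with mass at most $\Lambda$ and density at least $\sigma$. By Allard's compactness theorem (\cite{Si}, Theorem 42.7), $\mathcal C$ is closed.

Fix $i\in\N$. By \eqref{deriv}, every sequence $\eps_k\to0$ in $\mathcal D\setminus\mathcal B_i$ satisfies \eqref{ent}. Theorem \ref{main} therefore yields $\delta_i>0$ such that $\on{dist}(\pi(\eps),\mathcal C)\le1/i$ for all $\eps\in\mathcal D\setminus\mathcal B_i$ with $\eps\le\delta_i$. We may assume that $\delta_i$ decreases to zero, and we set
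\[
\mathcal G=\bigcup_i\ (\delta_{i+1},\delta_i]\cap(\mathcal D\setminus\mathcal B_i).
\]
Up to a null set, $(0,\delta_i]\setminus\mathcal G\subset\mathcal B_i$ for every $i$. So $\mathcal G$ has logarithmic density one by \eqref{bad}. If $\eps_k\to0$ in $\mathcal G$, a subsequence of $\pi(\eps_k)$ converges to an element of $\mathcal C$. This gives (i) and the second part of \eqref{equi}, and the first part follows by taking the trace. Proposition \ref{quant} below derives the remaining assertions from these two.

Now let $\mathcal F$ be the collection of paths from $a$ to $b$. It is invariant because $a$ and $b$ are critical points. To bound $\beta$ from above we use a triangulation of $M$, as in \cite{St}. Let $f$ be affine on each simplex, with pairwise different values at the vertices. Then $f$ is Lipschitz and $\on{vol}\{|f-s|\le\eps\}\le C\eps$ for all $s$. Let $\psi$ be smooth with $\psi=0$ on $(-\infty,-1]$ and $\psi=1$ on $[1,\infty)$. Along the path $s\mapsto a+(b-a)\psi((s-f)/\eps)$ the energy is at most $C$.

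For the lower bound we use the number $\delta_0$ and the function $h_a$ from section 2.1. Every path contains a map $u$ for which $h_a(u)$ has mean value $\delta_0^2/2$. Since $|h_a-\delta_0^2/2|+W\ge c>0$ on $\R^N$, the Poincar\'e inequality and \eqref{bv} give
\[
c\on{vol}(M)\le C\int_M|\nabla h_a(u)|+\int_MW(u)\le CE_\eps(u).
\]
Hence $\inf\beta>0$ and $\mu\ne0$.
\end{proof}

We make no claim about the parameters outside $\mathcal G$, and we do not study the singular set of $\Sigma$ for $n\ge3$.

Let us compare these results with earlier work. Minimizers of \eqref{energy} are described in all dimensions by the $\Gamma$-convergence theorems of Baldo \cite{Ba} and Fonseca \& Tartar \cite{FT}. Laux \& Simon \cite{LS} treated the gradient flow under the assumption that the energies converge to the weighted perimeter of the limiting partition. That assumption excludes multiple layers, which Theorem \ref{main} allows.

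The closest work on general critical points is Bethuel's planar theorem \cite{Be}. Dai, Fu, Wang \& Wang have extended his theory to Neumann boundary conditions \cite{D1} and to the parabolic equation \cite{D2}, again in two dimensions. The planar theory has to allow for pseudo-profiles and does not give equipartition or \eqref{identity}. To our knowledge Corollary \ref{coro} is therefore new also for $n=2$.

Differentiating a min-max value with respect to a parameter is Struwe's monotonicity trick \cite{S1}, \cite{S2}. Besides \cite{La}, entropy conditions obtained in this way are central to Rivi\`ere's viscosity method for minimal surfaces \cite{Ri}. In these works the derivative of the energy density is non-negative, so that a bound for its integral is a bound on every ball. The discrepancy has no sign, and \eqref{ent} by itself gives no local information. This is the main difficulty here. We overcome it by replacing the radial vector field in the Pohozaev identity by a global field built from the heat flow of the energy measure. The heat flow and its Boltzmann entropy have recently been applied to measures with a differential constraint by Gennaioli \& Rindler \cite{GR} and by De Philippis, Gennaioli, Pigati \& Rindler \cite{DGPR}; see also Firester \& Tsiamis \cite{FiT}. We share this tool with them, but do not use their results.

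The paper is organized as follows. In section 2 we prove (i) and (ii). After some estimates on the scale $\eps$ we introduce the stress-energy tensor, and in Lemma \ref{poho} we prove the Pohozaev type estimate. Together with \eqref{ent} it carries a lower density bound from the scale $\eps$ to all larger scales. In section 3 we blow up at a typical point of $\Sigma$, select a good normal line, and show that on this line no energy is lost between the connections. Section 4 contains the proof of Lemma \ref{entropy}.

We write $m=n-1$, $d(y)=\on{dist}(y,Z)$ and $A:B=\sum A_{ij}B_{ij}$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $M\subset\R^L$, $W$ and $\Lambda$.

\section{Equipartition and stationarity}

In this section we prove parts (i) and (ii) of Theorem \ref{main}. That $\Sigma$ is closed and $\theta\ge\sigma$ will follow in section 3.

\subsection{Estimates on the scale $\eps$}
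Fix $\delta_0>0$ such that the balls $B_{3\delta_0}(a)$, $a\in Z$, are disjoint and
\begin{align}
c|y-a|^2\le W(y)\le C\,(y-a)\cdot DW(y)\qquad\text{on }B_{2\delta_0}(a). \label{well}
\end{align}
Together with \eqref{growth} this gives $W\ge c\,d^2$ on $\R^N$. The functions $h_a(y)=\min\{|y-a|,\delta_0\}^2$ satisfy
\begin{align}
|\nabla h_a(u)|\le C\sqrt{W(u)}\,|\nabla u|\le Ce_\eps(u) \label{bv}
\end{align}
for every $u\in W^{1,2}(M,\R^N)$.

If $u$ solves \eqref{AC}, then \eqref{growth} and the maximum principle for $|u|^2$ give $|u|\le R_W$. Elliptic estimates on balls of radius comparable to $\eps$ then yield
\begin{align}
|u|+\sum_{i=1}^3\eps^i|\nabla^iu|\le C. \label{reg}
\end{align}
Let $u_k$ be critical points with $\eps_k\to0$ and bounded energy. By \eqref{bv} the functions $h_a(u_k)$ are bounded in $BV$, and $W(u_k)\to0$ in $L^1$. Hence a subsequence of $u_k$ converges almost everywhere and in $L^1$ to some $u_0\in BV(M,Z)$, as in \cite{Ba}, \cite{FT}.

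The next lemma says that there is little energy near the wells. Estimates of this kind also play a role in \cite{HT} and \cite{Be}.

\begin{lemma}\label{near}
Let $u$ solve \eqref{AC} on a Riemannian manifold, and let $\eta$ be a smooth function with compact support and $0\le\eta\le1$. Then for every $\delta>0$
\begin{align}
\int_{\{d(u)<\delta\}}\eta\,e_\eps(u)\le C\delta\int_{\on{spt}\eta}\big(e_\eps(u)+\eps|\nabla\eta|^2\big), \label{near1}
\end{align}
where $C$ depends only on $W$. Consequently
\begin{align}
\int\eta\,d(u)^{-1/2}e_\eps(u)\le C\int_{\on{spt}\eta}\big(e_\eps(u)+\eps|\nabla\eta|^2\big). \label{near2}
\end{align}
\end{lemma}

\begin{proof}
We may assume $\delta\le\delta_0$. Choose a smooth $\psi:[0,\infty)\to[0,2\delta]$ with $\psi(s)=s$ for $s\le\delta$, $\psi(s)=0$ for $s\ge2\delta_0$ and $\psi'\ge-C\delta$. Put
\[
Y(y)=\psi(|y-a|)\frac{y-a}{|y-a|}\quad\text{on }B_{2\delta_0}(a),\ a\in Z,
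\]
and $Y=0$ elsewhere. The symmetric matrix $DY$ has the eigenvalues $\psi'(s)$ and $\psi(s)/s$, where $s=|y-a|$. So $DY\ge-C\delta I$ everywhere and $DY=I$ on $\{d<\delta\}$. By \eqref{well}, $Y\cdot DW\ge0$ everywhere and $Y\cdot DW\ge cW$ on $\{d<\delta\}$. Testing \eqref{AC} with $\eps^{-1}\eta\,Y(u)$ gives
\[
\int_{\{d(u)<\delta\}}\eta\Big(\eps|\nabla u|^2+c\frac{W(u)}\eps\Big)\le C\delta\int\eta\,\eps|\nabla u|^2+2\delta\int\eps|\nabla\eta||\nabla u| ,
\]
and \eqref{near1} follows. In particular the set $\{d(u)=0\}$ carries no energy. To obtain \eqref{near2}, write $d^{-1/2}=\int_0^\infty 1_{\{d<\lambda^{-2}\}}\,d\lambda$ and apply \eqref{near1} for $\lambda\ge1$.
\end{proof}

\begin{lemma}\label{ode}
Let $\omega''=DW(\omega)$ on $\R$ and $E(\omega)<\infty$. Then $\omega$ has limits $\omega(\pm\infty)\in Z$. If $d(\omega)\le\delta_0$ on $\R$, then $\omega$ is a constant in $Z$. Otherwise $E(\omega)\ge\sigma$, where $\sigma>0$ depends only on $W$.
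\end{lemma}

\begin{proof}
Since $\omega'\in L^2$, the function $d(\omega)$ is uniformly continuous. It is square integrable, so it tends to zero at $\pm\infty$, and the limits exist because $Z$ is finite. Let $a=\omega(-\infty)$. If $d(\omega)\le\delta_0$, then $\omega$ stays in $\overline B_{\delta_0}(a)$. By \eqref{well} the bounded function $|\omega-a|^2$ is then convex, hence zero. Otherwise $h_a(\omega)$ passes from $0$ to $\delta_0^2$, and \eqref{bv} gives $E(\omega)\ge c\delta_0^2=:\sigma$.
\end{proof}

\subsection{Stress-energy tensor}
Let $P(x)$ be the orthogonal projection of $\R^L$ onto $T_xM$. We regard the stress-energy tensor of a critical point $u$ as the symmetric $L\times L$ matrix
\[
T=e_\eps(u)P-\eps\,du\otimes du,\qquad du\otimes du=\sum_{\alpha=1}^N\nabla u^\alpha\otimes\nabla u^\alpha .
\]
Since $\eps|\nabla u|^2\le2e_\eps(u)$, we have $-e_\eps(u)I\le T\le e_\eps(u)I$. Moreover
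\begin{align}
\on{tr}T=m\,e_\eps(u)-\xi_\eps(u)=(m-1)e_\eps(u)+\frac{2W(u)}\eps. \label{trace}
\end{align}
Equation \eqref{AC} implies that $T$ is divergence free on $M$, that is
\begin{align}
\int_MT:DX\,dv_g=0\qquad\text{for all $X$ tangent to $M$}. \label{div}
\end{align}
If $X$ is normal to $M$, then $T:DX=-\sum T(e_i,e_j)\,\mathrm{II}(e_i,e_j)\cdot X$, where $(e_i)$ is an orthonormal basis of $T_xM$ and $\mathrm{II}$ is the second fundamental form. Write $\mu=e_\eps(u)\,dv_g$ and $T\,dv_g=A\mu$. Then, with a constant $c_M$ depending only on $\mathrm{II}$,
\begin{align}
-I\le A\le I,\qquad\Big|\int A:DX\,d\mu\Big|\le c_M\int|X|\,d\mu\quad\text{for all }X\in C^1(\R^L,\R^L). \label{adm}
\end{align}

We call a pair $(\mu,A)$ \emph{admissible} if $\mu$ is a non-zero finite measure on $M$ and $A$ is a Borel field of symmetric matrices satisfying \eqref{adm}. Such pairs are close to the generalized varifolds of Ambrosio \& Soner \cite{AS}, except that nothing is assumed about the trace. We put
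\[
\Xi=\int(m-\on{tr}A)\,d\mu .
\]
For the pair of a critical point, \eqref{trace} shows that $\Xi=\int_M\xi_\eps(u)\,dv_g$.

\subsection{A Pohozaev type estimate}
Let $(\mu,A)$ be admissible and let $G_t(x)=(4\pi t)^{-L/2}e^{-|x|^2/4t}$ be the heat kernel of $\R^L$. We set $\rho_t=G_t*\mu$ and consider the $m$-dimensional Gaussian density ratio
\[
\Theta_t(x)=(4\pi t)^{\frac{L-m}2}\rho_t(x)=(4\pi t)^{-\frac m2}\int e^{-|x-y|^2/4t}\,d\mu(y).
\]
Instead of following $\Theta_t$ at one point, we follow the mean of its logarithm,
\begin{align}
H(t)=\int_{\R^L}\rho_t\log\Theta_t\,dx=\int\!\!\int_{\R^L}G_1(z)\log\Theta_t(y+\sqrt t\,z)\,dz\,d\mu(y). \label{H}
\end{align}
The role of the radial vector field is taken by
\[
X_t=2t\,G_t*\nabla\log\rho_t,\qquad\text{and we put}\quad\Gamma_t=I+DX_t .
\]

\begin{lemma}\label{poho}
The matrix $\Gamma_t$ is symmetric and non-negative, and
\begin{align}
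\int|X_t|\,d\mu\le C\sqrt t\,\mu(M),\qquad\int|\Gamma_t|^2\,d\mu\le C\mu(M). \label{poho1}
\end{align}
The function $Q(t)=\int(I-A):\Gamma_t\,d\mu$ is non-negative, and for $0<s\le t\le1$
\begin{align}
\Big|H(t)-H(s)-\int_s^t\frac{Q(\tau)}{2\tau}\,d\tau+\frac\Xi2\log\frac ts\Big|\le C\mu(M). \label{poho2}
\end{align}
\end{lemma}

\begin{proof}
For fixed $x$ and $t$ let $\langle\cdot\rangle$ be the mean with respect to the probability measure $\rho_t(x)^{-1}G_t(x-y)\,d\mu(y)$, and let $z=(y-x)/\sqrt{2t}$. Differentiation under the integral gives
\begin{align}
\sqrt{2t}\,\nabla\log\rho_t=\langle z\rangle,\qquad S_t:=I+2t\,\nabla^2\log\rho_t=\langle z\otimes z\rangle-\langle z\rangle\otimes\langle z\rangle\ge0. \label{cov}
\end{align}
The inequality is the Euclidean case of Hamilton's matrix Harnack estimate \cite{Ha}. Since $\mu$ has compact support, $S_t$ is bounded in $x$, $\nabla\log\rho_t$ grows at most linearly, and $\rho_t$ and its derivatives have Gaussian decay. This justifies the convolutions and the integration by parts below. In particular $\Gamma_t=G_t*S_t\ge0$, and $Q\ge0$ because $A\le I$.

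By Fubini's theorem, $\int\rho_t\langle|z|^p\rangle\,dx=C(L,p)\mu(M)$ for $p\ge0$. Using Jensen's inequality and $|S_t|\le\on{tr}S_t\le\langle|z|^2\rangle$ we get
\begin{align*}
\int|X_t|\,d\mu&\le\sqrt{2t}\int\rho_t\langle|z|\rangle\,dx,\\
\int|\Gamma_t|^2\,d\mu&\le\int\rho_t|S_t|^2\,dx\le\int\rho_t\langle|z|^4\rangle\,dx ,
\end{align*}
which proves \eqref{poho1}.

From $\partial_t\rho_t=\Delta\rho_t$ and $\int\rho_t\,dx=\mu(M)$ we obtain
\begin{align*}
2tH'(t)&=2t\int\rho_t\,\Delta\log\rho_t\,dx+(L-m)\mu(M)\\
&=\int\rho_t(\on{tr}S_t-m)\,dx=\int(\on{tr}\Gamma_t-m)\,d\mu .
\end{align*}
Now $\on{tr}\Gamma_t=(I-A):\Gamma_t+A:DX_t+\on{tr}A$, and therefore
\[
2tH'(t)=Q(t)-\Xi+\int A:DX_t\,d\mu .
\]
By \eqref{adm} and \eqref{poho1} the last integral is at most $C\sqrt t\,\mu(M)$ in absolute value. Dividing by $2t$ and integrating gives \eqref{poho2}.
\end{proof}

For a critical point we can estimate $H$ at both ends of the interval $[\eps^2,1]$. This leads to the following bounds.

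\begin{proposition}\label{scales}
Let $u$ be a critical point of $E_\eps$ with $0<E_\eps(u)\le\Lambda$, and let $H$ and $\Xi$ belong to its admissible pair. Then
\begin{align}
\Xi\,\log\frac1\eps&\ge-C, \label{lower}\\
H(t)&\ge-C-\max\{\Xi,0\}\log\frac1\eps\qquad\text{for }\eps^2\le t\le1. \label{Hlower}
\end{align}
\end{proposition}

\begin{proof}
Let $y\in M$ and $\delta=d(u(y))>0$. By \eqref{reg} we have $\delta\le C$, and $d(u)\ge\delta/2$ on the geodesic ball of radius $c\delta\eps\le\eps$ around $y$. Since $W\ge c\,d^2$, it follows that $\mu(B_\eps(y))\ge c\,\delta^{n+2}\eps^m$. Hence
\[
\Theta_{\eps^2}(y+\eps z)\ge c\,d(u(y))^{n+2}e^{-(|z|+1)^2/4}\qquad\text{for all }z\in\R^L .
\]
We insert this into \eqref{H}. Using $\log d\ge-2d^{-1/2}$ and \eqref{near2} with $\eta=1$, we find
\[
H(\eps^2)\ge-C\mu(M)-C\int d(u)^{-1/2}\,d\mu\ge-C .
\]
Since $Q\ge0$, estimate \eqref{poho2} with $s=\eps^2$ now gives
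\[
H(t)\ge-C-\frac\Xi2\log\frac t{\eps^2}\qquad\text{for }\eps^2\le t\le1 .
\]
This implies \eqref{Hlower}. For $t=1$ it implies \eqref{lower}, because $\Theta_1\le\Lambda$ and so $H(1)\le\Lambda^2$.
\end{proof}

\subsection{Proof of parts (i) and (ii)}
\begin{proof}
Let $\mu_k$, $T_k$ and $\Xi_k$ belong to $u_k$. By \eqref{ent} we may pass to a subsequence such that $\Xi_k\log(1/\eps_k)\le K$ for some $K>0$, and such that
\[
\mu_k\rightharpoonup\mu,\qquad T_k\,dv_g\rightharpoonup A\mu,\qquad\frac{W(u_k)}{\eps_k}\,dv_g\rightharpoonup w\mu
\]
with $0\le w\le1$. If $\mu=0$ we take $\Sigma=\emptyset$. Otherwise $(\mu,A)$ is admissible, $A=PAP$, and $\int A:DX\,d\mu=0$ for tangent vector fields $X$. From now on $H$, $\Xi$, $Q$, $X_t$ and $\Gamma_t$ refer to this limit pair.

By \eqref{lower} we have $\Xi_k\to0$. For fixed $t$ the functions $G_t*\mu_k$ converge pointwise and have a common Gaussian bound, so \eqref{Hlower} passes to the limit by dominated convergence. Thus
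\begin{align}
\Xi=0\qquad\text{and}\qquad H(t)\ge-C-K\quad\text{for all }0<t\le1. \label{limit}
\end{align}

\noindent\underline{Step 1:} $A$ is an orthogonal projection $\mu$-almost everywhere.

From \eqref{poho2} and \eqref{limit} we get $\int_0^1Q(t)\,dt/t<\infty$. So there are $t_j\to0$ with $Q(t_j)\to0$. By \eqref{poho1} we may assume that $\Gamma_{t_j}\rightharpoonup\Gamma$ weakly in $L^2(\mu)$. Then $\Gamma$ is symmetric and non-negative, and $\int(I-A):\Gamma\,d\mu=0$. Two non-negative symmetric matrices whose scalar product vanishes have product zero. Hence
\begin{align}
\Gamma=A\Gamma\qquad\mu\text{-a.e.} \label{alg}
\end{align}
Next let $\Phi$ be a smooth field of $L\times L$ matrices and insert $X=\Phi X_t$ into \eqref{adm}. By \eqref{poho1},
\[
\Big|\int A:\big(\Phi(\Gamma_t-I)\big)\,d\mu\Big|\le C(\Phi)\int|X_t|\,d\mu\le C(\Phi)\sqrt t .
\]
In the limit $\int\Phi:\big(A(\Gamma-I)\big)\,d\mu=0$. As $\Phi$ is arbitrary, $A\Gamma=A$. With \eqref{alg} this gives $\Gamma=A$ and $A^2=A$.

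\medskip
\noindent\underline{Step 2:} $\on{tr}A=m$ and $w=\frac12$ hold $\mu$-almost everywhere.

On the set $\{d(u_k)\ge\delta\}$ we have $e_{\eps_k}(u_k)\le C/\eps_k\le C\delta^{-2}W(u_k)/\eps_k$ by \eqref{reg}. By \eqref{near1} the complement of this set carries energy at most $C\delta$. In the limit, $\mu$ is bounded by the sum of $C\delta^{-2}w\mu$ and a measure of mass at most $C\delta$. So $\mu(\{w=0\})\le C\delta$ for every $\delta$, and $w>0$ almost everywhere.

By \eqref{trace} we have $\on{tr}A=m-1+2w>m-1$. Step 1 shows that $\on{tr}A$ is an integer, so $\on{tr}A\ge m$. Since $\Xi=0$, equality holds almost everywhere, and then $w=\frac12$.

\medskip
\noindent\underline{Step 3:} The limit is a stationary rectifiable varifold.

By the first two steps, $A(x)$ is the projection onto an $m$-plane in $T_xM$. So $(\mu,A)$ defines an $m$-varifold $V$ which is stationary in $M$ and has bounded mean curvature in $\R^L$. By the monotonicity formula (\cite{Si}, \S40), $\mu(B_r(x))\le Cr^m$ for all $x\in\R^L$ and $r>0$, and the $m$-dimensional density of $\mu$ exists everywhere. In particular $\Theta_t\le C$ for all $t$.

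Suppose that the density vanishes at $y$. Then $\Theta_t(y)\to0$ as $t\to0$, and so for every $z$
\[
\Theta_t(y+\sqrt t\,z)\le2^{m/2}e^{|z|^2/4}\,\Theta_{2t}(y)\to0 .
\]
If such points $y$ formed a set of positive $\mu$-measure, then \eqref{H}, the bound $\Theta_t\le C$ and Fatou's lemma would give $H(t)\to-\infty$. This contradicts \eqref{limit}, so the density is positive $\mu$-almost everywhere.

Allard's rectifiability theorem (\cite{Si}, Theorem 42.4) states that a varifold with this property and with bounded first variation is rectifiable. Thus $\mu=\theta\,\HH^m\res\Sigma$ with $\Sigma$ countably $m$-rectifiable and $\theta>0$, and $A=P-\nu\otimes\nu$. Finally $\eps_k\,du_k\otimes du_k\,dv_g=P\mu_k-T_k\,dv_g$ converges to $\nu\otimes\nu\,\mu$. This proves (i) and (ii).
\end{proof}

\section{Energy identity}

In this section we complete the proof of Theorem \ref{main} by means of the following statement, in which \eqref{ent} is no longer assumed.

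\begin{proposition}\label{quant}
Let $\eps_k\to0$ and let $u_k$ be critical points with $E_{\eps_k}(u_k)\le\Lambda$ and $u_k\to u_0$ in $L^1$. Suppose that {\rm(i)} and {\rm(ii)} hold for a countably $m$-rectifiable set $\Sigma$ and a positive function $\theta$. Then {\rm(iii)} holds, and one can take $\Sigma=\on{spt}\mu$ and $\theta\ge\sigma$.
\end{proposition}

\subsection{Blow-up}
For $\HH^m$-almost every $x\in\Sigma$ the measure $\mu$ has the approximate tangent plane $T_x\Sigma$ with multiplicity $\theta(x)$, the point $x$ is a Lebesgue point of $\nu\otimes\nu$ with respect to $\mu$, and the traces $u_0^\pm(x)\in Z$ exist (\cite{AFP}, Theorem 3.77). We fix such a point and write $\theta=\theta(x)$ and $a^\pm=u_0^\pm(x)$. In this section constants may depend on $\theta$.

We use normal coordinates $(y,s)\in\R^m\times\R$ at $x$ with $\partial_s=\nu(x)$, and we dilate them by factors $1/r_j\to\infty$. If $k_j\to\infty$ fast enough, the maps $v_j=u_{k_j}\circ\exp_x(r_j\,\cdot)$ solve \eqref{AC} with the parameter $\tilde\eps_j=\eps_{k_j}/r_j\to0$, for metrics $g_j$ which converge smoothly on compact sets to the Euclidean metric. Denoting their energy densities by $e_j$, we can also arrange that, locally in $\R^n$,
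\begin{align}
e_j\,dy\,ds&\rightharpoonup\theta\,\HH^m\res\{s=0\}, \label{b1}\\
\tilde\eps_j|\nabla_yv_j|^2&\to0\quad\text{in }L^1, \label{b2}\\
v_j&\to v_\infty\quad\text{in }L^1,\qquad v_\infty(s)=a^\pm\ \text{ for }\pm s>0. \label{b3}
\end{align}
Here \eqref{b2} comes from the second part of \eqref{equi}. The estimate \eqref{reg} is invariant under this scaling. By \eqref{near2} and \eqref{b1} we have, on $U=B_2^m\times(-2,2)$,
\begin{align}
\int_Ud(v_j)^{-1/2}e_j\le C. \label{b4}
\end{align}

\subsection{Choice of a normal line}
Fix $\chi\in C_c^\infty((-2,2),[0,1])$ with $\chi=1$ on $[-1,1]$, and let
\[
f_j(y)=\int\chi(s)\,e_j(y,s)\,ds .
\]
The following is a version of Allard's strong constancy lemma \cite{Al2}; see also \cite{ADHR}. We include the short proof.

\begin{lemma}\label{const}
A subsequence of $f_j$ converges to $\theta$ in measure on $B_1^m$.
\end{lemma}

\begin{proof}
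We apply \eqref{div} to $v_j$ and $X=\chi(s)\varphi(y)\partial_{y_i}$, where $\varphi\in C_c^\infty(B_2^m)$. The leading term is $\int f_j\,\partial_i\varphi\,dy$. In every other term, $\varphi$ or one of its first derivatives is multiplied by a smooth coefficient bounded by $o(1)e_j+C\tilde\eps_j|\nabla_yv_j||\nabla v_j|$. By \eqref{b1} and \eqref{b2} these coefficients tend to zero in $L^1(U)$. Integrating them in $s$ we find
\[
\partial_if_j=\sum_{h=1}^m\partial_hF_j^{ih}+b_j^i,\qquad F_j,\ b_j\to0\ \text{ in }L^1(B_2^m).
\]
Now fix $\varphi\in C_c^\infty(B_2^m)$ with $\varphi=1$ on $B_1^m$. Then $\partial_i(\varphi f_j)=\sum_h\partial_h(\varphi F_j^{ih})+\tilde b_j^i$, where $\tilde b_j$ is supported in $B_2^m$ and bounded in $L^1$. With the fundamental solution $\mathcal N$ of the Laplacian on $\R^m$,
\[
\varphi f_j=\sum_{i,h}\partial_i\partial_h\big(\mathcal N*(\varphi F_j^{ih})\big)+\sum_i\partial_i\mathcal N*\tilde b_j^i .
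\]
The first sum tends to zero in the sense of distributions. It also tends to zero in measure, by the weak $L^1$ estimate of Calder\'on and Zygmund (for $m=1$ it equals $\varphi F_j$). The second sum is precompact in $L^1_{\rm loc}$ because $\nabla\mathcal N\in L^1_{\rm loc}$. So along a subsequence $\varphi f_j$ converges in measure and in distributions to one and the same function. By \eqref{b1} this function is $\theta\varphi$.
\end{proof}

We now select a line with the help of the maximal function, as Lin \& Rivi\`ere \cite{LR} select slices of harmonic maps. There are points $y_j\in B_1^m$ such that
\begin{align}
&\int_{-1}^1e_j(y_j,s)\,ds\to\theta, \label{l1}\\
&\int_{\frac12<|s|<2}\big(e_j(y_j,s)+|v_j(y_j,s)-v_\infty(s)|\big)\,ds\to0, \label{l2}\\
&\sup_{0<r<1}r^{-m}\int_{B_r^m(y_j)\times(-2,2)}\tilde\eps_j|\nabla_yv_j|^2\to0, \label{l3}\\
&\int_{-2}^2d(v_j(y_j,s))^{-1/2}e_j(y_j,s)\,ds\le C. \label{l4}
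\end{align}
Indeed, regard the left-hand sides as functions of the point in $B_1^m$. The one in \eqref{l2} tends to zero in measure by \eqref{b1} and \eqref{b3}. The one in \eqref{l1} then tends to $\theta$ in measure by Lemma \ref{const}. The one in \eqref{l3} tends to zero in measure by \eqref{b2} and the weak $L^1$ estimate for the maximal function. Finally, by \eqref{b4}, estimate \eqref{l4} holds on at least half of $B_1^m$ if $C$ is large.

\subsection{Proof of the energy identity}
\begin{proof}[Proof of Proposition \ref{quant}]
Put
\[
\gamma_j(\tau)=v_j(y_j,\tilde\eps_j\tau),\qquad\hat e_j(\tau)=\tilde\eps_je_j(y_j,\tilde\eps_j\tau),\qquad J_j=[-1/\tilde\eps_j,1/\tilde\eps_j].
\]
By \eqref{l1} we have $\int_{J_j}\hat e_j\,d\tau\to\theta$. We begin with two observations.

First, let $\tau_j\in J_j$ be any sequence. By \eqref{reg}, a subsequence of the maps
\[
(y,\tau)\mapsto v_j\big(y_j+\tilde\eps_jy,\ \tilde\eps_j(\tau_j+\tau)\big)
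\]
converges in $C^2_{\rm loc}(\R^n)$ to a solution of $\Delta\omega=DW(\omega)$. Taking $r=R\tilde\eps_j$ in \eqref{l3}, with $R$ arbitrary, we see that $\omega$ does not depend on $y$. Thus $\omega''=DW(\omega)$, and
\begin{align}
\gamma_j(\tau_j+\cdot)\to\omega,\qquad\hat e_j(\tau_j+\cdot)\to\tfrac12|\omega'|^2+W(\omega) \label{profile}
\end{align}
locally uniformly. By \eqref{l1} and \eqref{l2} we have $E(\omega)\le\theta$.

Second, let $\delta>0$. Since $|\gamma_j'|\le C$,
\begin{align}
\tau\in J_j,\ \ d(\gamma_j(\tau))\ge\delta\qquad\Longrightarrow\qquad\int_{\tau-1}^{\tau+1}\hat e_j\ge c(\delta)>0. \label{cost}
\end{align}
In view of \eqref{l2}, such points satisfy $|\tau|\le1+1/(2\tilde\eps_j)$ for large $j$. In particular their distance from the ends of $J_j$ tends to infinity.

Let $I_j=\{\tau\in J_j:d(\gamma_j(\tau))\ge\delta_0\}$. By \eqref{cost}, a maximal $2$-separated subset of $I_j$ has a bounded number of points. We pass to a subsequence along which this number is constant and all mutual distances converge in $[2,\infty]$, and we keep one point from each cluster. This gives $R_0>0$ and points $\tau_j^1<\dots<\tau_j^l$ in $I_j$ with
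\[
\tau_j^{i+1}-\tau_j^i\to\infty,\qquad I_j\subset\bigcup_{i=1}^l(\tau_j^i-R_0,\tau_j^i+R_0).
\]
For the moment $l=0$ is allowed. Let $\omega^i$ be the limit \eqref{profile} at $\tau_j^i$. It has finite energy and $d(\omega^i(0))\ge\delta_0$, so it is a connection.

For $R>R_0$ consider the neck region $N_j(R)=J_j\setminus\bigcup_i(\tau_j^i-R,\tau_j^i+R)$. We claim that
\begin{align}
\lim_{R\to\infty}\ \limsup_{j\to\infty}\ \sup_{N_j(R)}d(\gamma_j)=0. \label{neck}
\end{align}
Otherwise there are $\delta>0$ and, along a subsequence, points $\tau_j\in J_j$ with $d(\gamma_j(\tau_j))\ge\delta$ and $|\tau_j-\tau_j^i|\to\infty$ for all $i$. The distance of $\tau_j$ from $I_j$ and from the ends of $J_j$ tends to infinity. So the limit $\omega$ in \eqref{profile} has finite energy and satisfies $d(\omega)\le\delta_0$ on $\R$, while $d(\omega(0))\ge\delta$. This contradicts Lemma \ref{ode} and proves \eqref{neck}.

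By \eqref{l4},
\[
\int_{N_j(R)}\hat e_j\,d\tau\le C\sup_{N_j(R)}d(\gamma_j)^{1/2},
\]
so the necks carry no energy in the limit. Therefore
\[
\theta=\lim_{R\to\infty}\lim_{j\to\infty}\sum_{i=1}^l\int_{\tau_j^i-R}^{\tau_j^i+R}\hat e_j\,d\tau=\sum_{i=1}^lE(\omega^i).
\]
This is \eqref{identity}. Since $\theta>0$, we have $l\ge1$ and $\theta\ge\sigma$.

As $N_j(R)$ does not meet $I_j$, the curve $\gamma_j$ maps each component of $N_j(R)$ into a single ball $B_{\delta_0}(a)$, $a\in Z$. Take first $R$ and then $j$ large. For the component between $\tau_j^i$ and $\tau_j^{i+1}$, the values at its two ends show that $\omega^i(+\infty)=a=\omega^{i+1}(-\infty)$. For the two outer components, \eqref{l2} shows that $a=a^-$ and $a=a^+$, respectively. This proves \eqref{chain}.

We have shown that the density of $\mu$ is at least $\sigma$ at $\mu$-almost every point. The density of a stationary varifold is upper semicontinuous, so the same bound holds on all of $\on{spt}\mu$. Hence $\on{spt}\mu$ and $\Sigma$ differ by an $\HH^m$-null set, and we may take $\Sigma=\on{spt}\mu$ with $\theta$ equal to the density. This proves the Proposition, and with it Theorem \ref{main}.
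\end{proof}

\section{Proof of Lemma \ref{entropy}}

The proof of \eqref{deriv} is Struwe's argument \cite{S1}, \cite{S2} (see also section 4 of \cite{La}), applied to the increasing family $\eps E_\eps$. For \eqref{bad} a further input is needed, because $\beta$ itself need not be monotone. It is provided by \eqref{lower}.

\begin{proof}
Put $b(s)=\beta(e^{-s})$ for $s>0$. Since $E_{\eps'}\le\max\{\eps'/\eps,\eps/\eps'\}E_\eps$, we have $b(s')\le e^{|s-s'|}b(s)$. As $0\le b\le\Lambda$, the function $b$ is Lipschitz and $\beta$ is locally Lipschitz.

The functional $E_\eps$ satisfies the Palais--Smale condition. Indeed, a Palais--Smale sequence $w_j$ is bounded in $W^{1,2}$ by \eqref{growth}. Along a subsequence $w_j\rightharpoonup u$ in $W^{1,2}$, and $w_j\to u$ and $DW(w_j)\to DW(u)$ in $L^2$. Testing $dE_\eps(w_j)$ with $w_j-u$ then gives strong convergence. Weak solutions of \eqref{AC} are smooth because $DW$ grows at most linearly.

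\medskip
\noindent\underline{Step 1:} Proof of \eqref{deriv}.

Let $\beta$ be differentiable at $\eps$ and let $\eps_j\downarrow\eps$. Choose $F_j\in\mathcal F$ with
\[
\max_{F_j}E_{\eps_j}\le\beta(\eps_j)+(\eps_j-\eps)^2 .
\]
Let $\phi_t$ be the negative gradient flow of $E_\eps$. Since $\phi_1(F_j)\in\mathcal F$, there is $v_j\in F_j$ with $E_\eps(\phi_1(v_j))\ge\beta(\eps)$. Then
\begin{align}
\beta(\eps)\le E_\eps(\phi_1(v_j))\le E_\eps(v_j)\le\frac{\eps_j}\eps E_{\eps_j}(v_j)\le\beta(\eps)+o(1). \label{pinch}
\end{align}
Using $E_\eps(v_j)\ge\beta(\eps)$ we also get
\begin{align}
\frac12\int_M|\nabla v_j|^2&=\frac{\eps_jE_{\eps_j}(v_j)-\eps E_\eps(v_j)}{\eps_j^2-\eps^2}\nonumber\\
&\le\frac{\eps_j\beta(\eps_j)-\eps\beta(\eps)}{\eps_j^2-\eps^2}+o(1)=\frac{\beta(\eps)+\eps\beta'(\eps)}{2\eps}+o(1). \label{dir}
\end{align}
By \eqref{pinch} we have $\int_0^1\|dE_\eps(\phi_t(v_j))\|^2\,dt\to0$. So there are $t_j\in[0,1]$ such that $w_j=\phi_{t_j}(v_j)$ satisfies
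\[
\|dE_\eps(w_j)\|\to0,\qquad E_\eps(w_j)\to\beta(\eps),\qquad\|w_j-v_j\|_{W^{1,2}}\to0 .
\]
Along a subsequence, $w_j$ and $v_j$ therefore converge strongly to a critical point $u_\eps$ with $E_\eps(u_\eps)=\beta(\eps)$. From \eqref{dir} we conclude that
\[
\int_M\xi_\eps(u_\eps)\,dv_g=\eps\int_M|\nabla u_\eps|^2\,dv_g-\beta(\eps)\le\eps\beta'(\eps).
\]

\noindent\underline{Step 2:} Proof of \eqref{bad}.

With $\eps=e^{-s}$ let $f(s)=-s\,b'(s)=\eps\log(1/\eps)\beta'(\eps)$. We apply \eqref{lower}, which is trivial if the energy vanishes, to the critical point from Step 1. Together with \eqref{deriv} it gives $f\ge-C_0$ almost everywhere, where $C_0=C_0(M,W,\Lambda)$. On the other hand, for every $S>0$,
\[
\int_0^Sf(s)\,ds=-S\,b(S)+\int_0^Sb(s)\,ds\le\Lambda S .
\]
Chebyshev's inequality for the non-negative function $f+C_0$ yields
\[
\big|\{s\in(0,S):f(s)>K\}\big|\le\frac{\Lambda+C_0}K\,S .
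\]
For $S=\log(1/\delta)$ this is \eqref{bad}.
\end{proof}

\end{document}
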